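\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\E{\mathbb E}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\DD{\mathbb D}
\def\HH{\mathcal H}\def\FF{\mathcal F}\def\TT{\mathcal T}\def\sH{\mathsf H}
\def\la{\langle}\def\ra{\rangle}\def\om{\omega}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{The Luttinger liquid structure of lattice fermions\\ with convex repulsion at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider non solvable chains of spinless fermions with a convex short range repulsion, of any strength and at any filling. We prove that a ground state with finite compressibility is either an insulator or a one-component Luttinger liquid. In the second case its density fluctuations converge, in real and imaginary time, to a free boson with a single velocity, and the Haldane relations for the response functions hold. For the half-filled screened Coulomb chain we also prove that the compressibility is finite, so that the alternative is unconditional. The proof combines the Lieb--Robinson bound with the FKG inequality for a height function observed through noise.
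\end{abstract}

\section{Main results}

We study spinless fermions on the ring $\Z_L$, with Hamiltonian
\begin{equation}\label{ham}
H_L=-\frac12\sum_{x}(a^+_xa^-_{x+1}+a^+_{x+1}a^-_x)+\lambda\sum_{x<y}w_L(x-y)\,n_xn_y .
\end{equation}
Here $n_x=a^+_xa^-_x$ and $w_L(r)=\sum_{m\in\Z}w(|r+mL|)$. The coupling $\lambda\ge0$ is arbitrary, and $w$ is a \emph{convex short range repulsion}:
\begin{equation}\label{conv}
w(r-1)+w(r+1)\ge 2w(r)\quad(r\ge2),\qquad |w(r)|\le Ce^{-r/C}\quad(r\ge1).
\end{equation}
Examples are the chain with first and second neighbour repulsion, $w(1)\ge2w(2)\ge0$, and the screened Coulomb chain, $w(r)=e^{-r/r_0}/r$. The nearest neighbour case is the XXZ chain; in general no exact solution is known.

We fix the particle number $N$, and take periodic boundary conditions for $N$ odd and antiperiodic ones for $N$ even. The ground state $\Psi$ is then unique. We call $E_L$ its energy and put $H=H_L-E_L$. Let $L\to\infty$ along any sequence such that $N/L\to\rho$ and the expectations of local observables converge. We denote ground state expectations, and their limits, by $\la\cdot\ra$. By the Lieb--Robinson bound and $H\ge0$, the limits also exist when factors $e^{-zH}$, ${\rm Re}\,z\ge0$, are inserted between number conserving observables. We assume neither uniqueness nor clustering of the limit state.

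Let $j_x=\frac1{2i}(a^+_{x+1}a^-_x-a^+_xa^-_{x+1})$ and $\theta=\frac12\la a^+_0a^-_1+a^+_1a^-_0\ra$. Define a positive measure $S$ on $[-\pi,\pi)\times[0,\infty)$ by
\[
\la (n_x-\rho)e^{-tH}(n_0-\rho)\ra=\frac1{2\pi}\int e^{ikx-\om t}S(dk,d\om),
\]
and define $S^j$ in the same way from $j_x$. For $p_0\neq0$ the density and current \emph{response functions} are given by
\[
\hat\Omega(p,p_0)\,dp=\int_\om\frac{2\om\,S(dp,d\om)}{\om^2+p_0^2},\qquad
\hat D(p,p_0)\,dp=\theta\,dp-\int_\om\frac{2\om\,S^j(dp,d\om)}{\om^2+p_0^2}.
\]
By Lemma \ref{spec} below they are continuous, and the \emph{Drude weight} $D=\lim_{p_0\to0}\hat D(0,p_0)\ge0$ exists. The state is an \emph{insulator} if $D=0$. It has \emph{finite compressibility} if the static density response is bounded at small momentum: for some $k_0>0$, with $1/0=\infty$,
\begin{equation}\label{comp}
\int_\om\frac2\om\,S(dk,d\om)\le C\,dk\qquad\text{on }|k|<k_0 .
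\end{equation}
The density fluctuation on scale $\ell$ is $\rho_\ell(\varphi)=\sum_x\varphi(x/\ell)(n_x-\rho)$, for real $\varphi\in C_c^\infty(\R)$.

Haldane \cite{Ha} conjectured that the large scale behaviour of a conducting chain is that of a free boson, described by a velocity $v$ and a parameter $K$, however strong the interaction is. For non solvable chains, the resulting relations were proved by Benfatto and Mastropietro \cite{BM} without spin, and by Benfatto, Falco and Mastropietro \cite{BFM} with spin. The large scale dynamical response is treated in \cite{PSS}. These works use Renormalization Group expansions and need a small coupling.

Gaussian limits without a small parameter are known for related classical height models. Naddaf and Spencer \cite{NS} treat real valued heights with uniformly convex interaction. The recent results for integer heights concern zero slope and use special structure, such as the rotational invariance of the solvable six-vertex model \cite{DKLM} or inequalities for lattice Gaussian measures \cite{OAI}. To our knowledge the following theorem is the first one of its kind for non solvable lattice fermions at arbitrary coupling.

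\begin{theorem}\label{main}
Let $\lambda\ge0$ and assume \eqref{conv} and \eqref{comp}. If $D=0$, then $\la\rho_\ell(\varphi)^2\ra\to0$ as $\ell\to\infty$. If $D>0$, there is $v>0$ such that, with $K=\pi D/v$, the following hold.
\begin{enumerate}
\item The density fluctuations converge to the free boson. For ${\rm Re}\,z_i\ge0$,
\begin{multline}\label{boson}
\lim_{\ell\to\infty}\la e^{i\rho_\ell(\varphi_1)}e^{-\ell z_1H}e^{i\rho_\ell(\varphi_2)}\cdots e^{-\ell z_{n-1}H}e^{i\rho_\ell(\varphi_n)}\ra\\
=\exp\Big[-\frac12\sum_iC_{ii}(0)-\sum_{i<j}C_{ij}(z_i+\dots+z_{j-1})\Big],
\end{multline}
where $C_{ij}(z)=\frac K{2\pi}\int\frac{dk}{2\pi}|k|e^{-v|k|z}\overline{\hat\varphi_i(k)}\hat\varphi_j(k)$.
\item As $(p,p_0)\to0$ with $p_0\ne0$,
\begin{equation}\label{resp}
\hat D=\frac{vK}\pi\frac{p_0^2}{p_0^2+v^2p^2}+o(1),\qquad
\hat\Omega=\frac K{\pi v}\frac{v^2p^2}{p_0^2+v^2p^2}+o(1),
\end{equation}
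the second formula being valid in every cone $|p_0|\ge\epsilon|p|$. Hence $\kappa=\lim_{u\to0}\lim_{p\to0}\hat\Omega(p,up)$ satisfies the Haldane relations $v^2=D/\kappa$ and $\kappa=K/(\pi v)$.
\item The same $K$ governs the equal time fluctuations: the variance of $n_1+\dots+n_\ell$ is $(K/\pi^2+o(1))\log\ell$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{half}
Let $N=L/2$ and $w(r)=\int s^{r-1}\varpi(ds)$, where $\varpi\ne0$ is a finite positive measure with compact support in $[0,1)$. Then \eqref{comp} holds for every $\lambda>0$. In particular, at every coupling the half-filled screened Coulomb chain either is an insulator or satisfies items 1--3 of Theorem \ref{main}.
\end{theorem}

Thus, within this class, a conductor with finite compressibility cannot have several sound modes or non Gaussian density fluctuations. Some questions remain open. We do not prove \eqref{comp} at general filling, nor do we determine the couplings for which $D>0$. Unlike \cite{BFM}, we do not treat spin or the exponents of microscopic operators, and our $\kappa$ is defined along rays rather than at $p_0=0$.

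The proof represents the ground state as a stationary process of integer valued height functions. In \S\ref{s3} we show that the linear response has a scaling limit, which is a superposition of waves with a distribution $\nu$ of velocities. The argument sums correlations along tilted spacelike lines, in the spirit of Leontovich's dispersion relations \cite{Le}. In \S\ref{s4} we construct a scaling limit of the process and compute its generator, using spectral estimates of Kipnis--Varadhan type \cite{KV}.

The main difficulty is that the limit could contain slow variables other than the height, such as emergent conserved densities. We remove them in \S\ref{s5} by observing the height through Gaussian noise. This is the channel used in stochastic localization \cite{El}; noisy block averages appear, for another purpose, in \cite{OAI}. By the FKG inequality, the errors in predicting the future heights from the observation are positively correlated. They are therefore largest at zero momentum, where the prediction is trivial. In \S\ref{s6} causality then forces the equation of motion to be linear.

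\section{The height process}

\subsection{Definition of the process}

By the Jordan--Wigner transformation, the off-diagonal entries of $H$ in the occupation basis are $-1/2$ between configurations that differ by one jump, and zero otherwise. Hence $\Psi>0$, and $P_t=\Psi^{-1}e^{-tH}\Psi$ is a reversible Markov semigroup. Let $\eta(t)$ be the stationary process with law $\Psi^2$, and $\E$ its expectation. We identify a function $F(\eta)$ with the vector $F\Psi$.

The \emph{height} is defined by $h_x-h_{x-1}=\eta_x-N/L$ and $h_0\in\Z$. A jump from $x+1$ to $x$ raises $h_x$ by one, and the opposite jump lowers it. This determines $h_x(t)$ up to one integer constant. We let $H$ and $P_t$ act also on functions of the height, and write $\delta_tF$ for the increment of $F$ between the times $0$ and $t$.

For deterministic real $f_x(t)$ with $|f_x(t)|\le1$ we have
\begin{equation}\label{subg}
\E\exp\int\sum_xf_x(t)\,dh_x(t)\le\exp\int\sum_xf_x(t)^2dt .
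\end{equation}
Indeed, by the Feynman--Kac formula the left side is the expectation in $\Psi$ of an evolution in which the two hopping terms on the bond $(x,x+1)$ are multiplied by $e^{\pm f_x(t)}$. The Hermitian part of the modified Hamiltonian is at least $-\frac12\sum_x(\cosh f_x(t)-1)$.

We use the Lieb--Robinson bound \cite{LR} in the following form. There is $c<\infty$ such that, uniformly in $L$, the operator $e^{itH}j_xe^{-itH}$ is within $Ce^{-(R-c|t|)/C}$ in norm of a number conserving operator supported in $[x-R,x+R]$.

\subsection{Positive correlations}

A function $\pi\ge0$ on $\Z^n$ is \emph{log-supermodular} if $\pi(h\vee h')\pi(h\wedge h')\ge\pi(h)\pi(h')$. We recall the following facts \cite{FKG,KR}. The property is preserved by products, by pointwise limits, and by fixing or summing over some of the variables. Under a log-supermodular probability, increasing functions are positively correlated, and their conditional expectations given some coordinates increase with those coordinates.

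\begin{lemma}\label{fkg}
$\Psi(h)$ and the kernel $e^{-tH}(h,h')$ are log-supermodular. Hence so is the weight of the heights at any finite set of space-time points, with counting measure on the additive constant.
\end{lemma}

\begin{proof}
The interaction is a constant plus $\frac\lambda2\sum_{x,y}w_L(x-y)\eta_x\eta_y$, where $w_L(0)$ can be given any value because $\sum\eta_x^2=N$. Its mixed derivative in $h_x,h_y$, $x\ne y$, is
\[
\lambda[2w_L(x-y)-w_L(x-y+1)-w_L(x-y-1)].
\]
By \eqref{conv} this is nonpositive if $w_L(0)$ is large. So the interaction factors in the Trotter formula are log-supermodular. The hopping factor of the bond $(x,x+1)$ is $A(h_x-h'_x)\prod_{y\ne x}1_{h_y=h'_y}$, times the constraints on the increments of $h$ and $h'$. Here $A(0)=1$, $A(\pm1)$ is small, and $A=0$ elsewhere. Each of these factors is a log-concave function of the difference of two variables, and so is log-supermodular. Finally, $\Psi$ is proportional to $\lim_{t\to\infty}e^{-tH}1$.
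\end{proof}

\subsection{Spectral representation}

Put $q(s)=(1-e^{-s})/s$, with $q(0)=1$. For a finitely supported real sequence $f$, let $B_t(f)=-t^{-1}\E[\sum_xf_x\delta_th_x\,|\,\eta(0)]$.

\begin{lemma}\label{spec}
There are positive measures $m_k=m_{-k}$ on $[0,\infty)$, of mass $\theta$ and weakly continuous in $k$, such that
\begin{equation}\label{Sm}
2S^j=\om\,m_k(d\om)\,dk,\qquad 2\om S=4\sin^2(k/2)\,m_k(d\om)\,dk .
\end{equation}
With $dM=m_k(d\om)dk/2\pi$ and $\chi$ bounded and continuous, in the limit $L\to\infty$,
\begin{align}
\E\Big(\sum_xf_x\delta_th_x\Big)^2&=t\int|\hat f|^2q(t\om)\,dM,\label{incr}\\
\E[B_s(f)\chi(H)B_t(g)]&=\int\bar{\hat f}\hat g\,q(s\om)q(t\om)\frac\om2\chi(\om)\,dM .\label{drift}
\end{align}
Moreover $G(x,t)=\int e^{ikx}\cos(\om t)\,dM$ satisfies
\begin{equation}\label{cone}
|G(x,t)|\le Ce^{-(|x|-c|t|)/C}.
\end{equation}
\end{lemma}

\begin{proof}
At finite $L$ the integrals over $k$ are sums. The drift of $h_x$ corresponds to the vector $\pm ij_x\Psi$, which is orthogonal to $\Psi$. Define $m_k$ on $\om>0$ by the first formula in \eqref{Sm}; this gives \eqref{drift}. The Feynman--Kac formula, expanded to second order, shows that the left side of \eqref{incr} is $t\theta\sum f_x^2-t\int_{\om>0}|\hat f|^2(1-q(t\om))dM$. This is nonnegative for all $t$, so $m_k$ has mass at most $\theta$. We put the missing mass at $\om=0$ and obtain \eqref{incr}. For $k\ne0$ the increments are bounded in $t$, so there is no atom, and the continuity equation gives the second formula in \eqref{Sm}.

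Since $H$ is real, $G(x,t)=\theta\delta_{x,0}-i\int_0^t\la[e^{isH}j_xe^{-isH},j_0]\ra ds$. Thus $G$ converges as $L\to\infty$, the measures $M$ converge weakly, and \eqref{cone} follows from the Lieb--Robinson bound. In the limit $\hat G(k,t)=\sum_xe^{-ikx}G(x,t)$ is jointly continuous and positive definite in $t$. It defines $m_k$ for every $k$.
\end{proof}

In particular,
\begin{equation}\label{Dm}
\hat D(p,p_0)=\int\frac{p_0^2\,m_p(d\om)}{\om^2+p_0^2},\qquad
\hat\Omega=\frac{4\sin^2(p/2)}{p_0^2}\hat D,\qquad D=m_0(\{0\}).
\end{equation}

\section{Linear response at large scales}\label{s3}

\subsection{The distribution of velocities}

\begin{lemma}\label{vel}
There is a measure $\nu$ on $[0,c]$, of mass $D$, such that the image of $m_k$ under $\om\mapsto\om/|k|$ converges vaguely to $\nu$ as $k\to0$.
\end{lemma}

\begin{proof}
Consider the distribution $G_\ell=\sum_xG(x,\ell t)\delta_{x/\ell}$ on $\R^2$. Its spatial Fourier transform $\hat G(k/\ell,\ell t)$ is bounded by $\theta$. For bounded $t$, \eqref{cone} shows that this transform equals, up to $o(1)$, its convolution in $k$ with a fixed Schwartz function. It is therefore asymptotically Lipschitz in $k$.

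Hence every sequence $\ell\to\infty$ has a subsequence along which, for all $k$, the image of $m_{k/\ell}$ under $\om\mapsto\ell\om$ converges vaguely to a measure $M_k$, vaguely continuous in $k$. Along it $G_\ell$ converges to a tempered distribution $G_\infty$, supported in $|x|\le c|t|$, with spatial transform $\int\cos(\om t)M_k(d\om)$.

For $|u|<1/c$ the sum $G^u(t)=\sum_xG(x,t+ux)$ converges locally uniformly and is positive definite. Let $D(u)$ be the atom at zero of its spectral measure. If $b$ is a Schwartz function, then $b(t-ux)$ decays rapidly on $|x|\le c|t|+2$. By \eqref{cone}, the region $|x|\ge c|t|+1$ contributes $o(1)$ to its pairing with $G_\ell$. Therefore
\begin{equation}\label{radon}
\la G_\infty,b(t-ux)\ra=\lim_{\ell\to\infty}\int G^u(\ell t)b(t)\,dt=D(u)\int b .
\end{equation}

Choose $\hat b\ge0$ in $C_c^\infty(\R\setminus0)$, so that $\int b=0$, and integrate \eqref{radon} against a smooth $\alpha(u)\ge0$ supported in $|u|<1/c$. The resulting test function has Fourier transform $2\pi\hat b(\om)\alpha(-k/\om)/|\om|\ge0$. It follows that $M_k$ is supported in $[0,c|k|]$.

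So $G_\infty$ is smooth in $t$, and $\partial_t^{2n}G_\infty(\cdot,0)$ is supported at $x=0$. Thus $\int\om^{2n}M_k(d\om)$ is a polynomial in $k$. Being bounded by $\theta(ck)^{2n}$, it is a multiple of $k^{2n}$. Hence $M_k$ is the image of $\nu=M_1$ under $v\mapsto v|k|$. The mass of $\nu$ equals that of $M_0$, which is $D$. Now \eqref{radon} reads
\[
\int\frac{\nu(dv)}{1-u^2v^2}=D(u),
\]
and this determines $\nu$ independently of the subsequence.
\end{proof}

From now on we assume \eqref{comp}. By \eqref{Sm}, $\int(k/\om)^2m_k(d\om)\le C$ for almost every small $k$. Hence $\int v^{-2}\nu(dv)<\infty$. By uniform integrability, the density $S(k)$ of the $k$-marginal of $S$ satisfies
\begin{equation}\label{Sk}
S(k)\le C|k|\quad(|k|<k_0),\qquad\frac{S(k)}{|k|}\to\int\frac{\nu(dv)}{2v}\quad(k\to0).
\end{equation}
If $D=0$, this proves Theorem \ref{main}. \emph{In the rest of the proof $D>0$, and we put $\sigma=D/2$.}

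\subsection{Ergodicity}

Pass to a subsequence of $L$ along which the joint laws of the height differences at integer times converge. All their moments converge too, by \eqref{subg}. The covariance domination used at the end of the next proof goes back to Newman \cite{Ne}.

\begin{lemma}\label{erg}
The limit law is ergodic under time translations. In particular, $S$ gives no mass to $\om=0$.
\end{lemma}

\begin{proof}
Let $s_T^2=\Var\delta_Th_0\le\theta T$. By Lemma \ref{vel}, $\int\om^{-1}dM=\infty$, so \eqref{incr} gives $s_T\to\infty$. For every $U\in L^2$,
\begin{equation}\label{small}
\Cov(U,\delta_Th_0)=o(s_T).
\end{equation}
Indeed, the covariance is bounded if $U$ is a coboundary of the time shift. If $U$ is invariant, it is linear in $T$ and $O(\sqrt T)$, hence zero. These two classes span a dense subspace.

Call $U$ \emph{increasing from $z$} if it is an $L^2$ function of finitely many height differences which increases in the heights when the height at the space-time point $z$ is fixed. Let $U$ be increasing from $z$ and $V$ from $z'$. Denote time translates by a subscript $T$, and put $\Delta=h_{z'_T}-h_z$. This differs from $\delta_Th_0$ by a term bounded in $L^2$.

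By Lemma \ref{fkg}, $\Cov(U,V_T|\Delta)\ge0$, the function $g(\Delta)=\E[U|\Delta]$ is monotone, and the law of $\Delta$ is log-concave. In particular its atoms are $O(1/s_T)$. For an independent copy $\Delta'$, \eqref{small} gives $\E|g(\Delta)-g(\Delta')||\Delta-\Delta'|=o(s_T)$. Thus $g(\Delta)-g(\Delta')\to0$ in probability, and $\Var g(\Delta)\to0$ by uniform integrability. The same holds for $\E[V_T|\Delta]$. Hence
\begin{equation}\label{liminf}
\liminf_{T\to\infty}\Cov(U,V_T)\ge0 .
\end{equation}

A height difference is increasing from one of its endpoints, and its negative is increasing from the other. So covariances of height differences tend to zero. If $Z$ is a bounded function of finitely many differences, there is a linear combination $A$ of differences such that $A\pm Z$ are increasing from a common point. Adding \eqref{liminf} for the two pairs $(A\pm Z,A\mp Z)$ gives $\limsup\Cov(Z,Z_T)\le0$. The invariant part of $Z$ is therefore constant.
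\end{proof}

\section{The scaling limit}\label{s4}

\subsection{Definition of the limit}

For a real function $f$ of compact support and bounded variation, put $f_x=\int_{x/\ell}^{(x+1)/\ell}f$ and $h(f)=\sum_xf_xh_x$. Up to the replacement of $N/L$ by $\rho$, we have $h(-\varphi')=\rho_\ell(\varphi)$. We write $\|f\|_s^2=\int|k|^{2s}|\hat f|^2dk/2\pi$ and $\|f\|=\|f\|_0$. The pairing $\la f,g\ra=\int fg$ is bilinear.

Let $\Lim$ denote the limit $L\to\infty$ followed by $\ell\to\infty$, both along arbitrary ultrafilters. Consider the families $F=(F_{\ell,L})$ of functions of $\eta$ which are \emph{uniformly square integrable}, that is $\Lim\E[|F|^2;|F|>R]\to0$ as $R\to\infty$. Modulo null families, they form the $L^2$ space of a probability space \cite{Lo}, whose expectation we still denote by $\E$.

The operators $P_{t\ell}$ induce a symmetric Markov semigroup on this space. Let $\HH$ be the subspace on which it is strongly continuous, and $-\sH$ its generator there. A family belongs to $\HH$ exactly when $\Lim\E|\delta_{t\ell}F|^2\to0$ as $t\to0$. So $\HH$ is closed under Lipschitz operations, and is the $L^2$ space of a sub-$\sigma$-algebra. On $\HH$, $\chi(\ell H)$ induces $\chi(\sH)$ for every bounded continuous $\chi$. This applies in particular to $e^{-z\ell H}$ with ${\rm Re}\,z\ge0$.

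We need three kinds of elements of $\HH$.

\smallskip\noindent a) For $g\in C_c^\infty$, let $\beta_t(g)=\ell B_{t\ell}(g)=t^{-1}[h(g)-P_{t\ell}h(g)]$. It is uniformly square integrable by \eqref{subg}. By \eqref{drift} and Lemma \ref{vel}, it belongs to $\HH$ and converges as $t\to0$ to an element $\beta(g)$, with
\begin{equation}\label{one}
\E[\beta(f)\chi(\sH)\beta(g)]=\int\frac{dk}{2\pi}\,\nu(dv)\,\bar{\hat f}\hat g\,\frac{v|k|}2\chi(v|k|).
\end{equation}
Thus $\beta(g)$ is in the domain of every power of $\sH$.

\smallskip\noindent b) If $\int f=0$, then $h(f)\in\HH$. Indeed, its average over the times $[0,T\ell]$ has limiting variance $O(1/T)$ by \eqref{comp}, and the remainder is controlled by \eqref{subg}. The momenta $|k|\ge k_0$ do not contribute, since the transform of $(f_x)$ is $O(1/\ell)$ there. By \eqref{Sk}, $\E h(f)^2\le C\|f\|_{-1/2}^2$, and we extend $h$ by continuity in this norm. The element $h(f)$ is orthogonal to $\ker\sH$, and $\sH h(f)=\beta(f)$ for smooth $f$.

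\smallskip\noindent c) Let $\TT$ be the set of real $e\in C_c^\infty$ with $\int e\in2\pi\Z$. For $e\in\TT$, $W(e)=e^{ih(e)}$ is a function of $\eta$ and belongs to $\HH$. We call $\FF$ the $\sigma$-algebra generated by the $W(e)$, and we call their linear combinations \emph{cylinder functions}.

\smallskip
Rounding $\ell$ down to a power of two only dilates space and time, in the limit, by a common factor. The right side of \eqref{boson} is invariant under such dilations. We therefore assume that $\ell$ is a power of two.

\subsection{The generator}

\begin{lemma}\label{ito}
For $e\in\TT$, $W(e)$ is in the domain of $\sH$, and
\begin{equation}\label{gen}
\sH W(e)=W(e)\big[i\beta(e)+\sigma\|e\|^2\big].
\end{equation}
\end{lemma}

\begin{proof}
The elements $\xi=P_{s\ell}\zeta$, with $s>0$ and $\zeta$ bounded, span a core for $\sH$. Put $W=W(e)$ and $F=\xi W$. Then $F$ is bounded and $\ell\,\E[\bar FHF]\le C$. Fix an integer $\tau$, and put $\delta=\delta_\tau$ and $Y=\delta h(e)$. We have $\delta\xi=O(\ell^{-1/2})$ in $L^2$ and, by \eqref{subg}, $Y=O(\ell^{-1/2})$ in every $L^p$. Taylor's formula gives
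\[
\E[\delta\xi\,\delta W]=i\E[\delta F\,Y]+\E[FY^2]+O(\ell^{-3/2}),
\]
with $F$ evaluated at time $0$. By reversibility,
\begin{equation}\label{two}
\E[W\sH\xi]=\Lim\frac\ell{2\tau}\E[\delta\xi\,\delta W]=\Lim\Big\{i\E[F\,\ell B_\tau(e)]+\frac\ell{2\tau}\E[FY^2]\Big\}.
\end{equation}
We let $\tau\to\infty$, noting that $\epsilon_\tau=\int_{\om>0}q(\tau\om)m_0(d\om)\to0$.

\emph{The first term.} By the Cauchy--Schwarz inequality, \eqref{drift} and Lemma \ref{vel},
\[
\Lim\big|\E[F(\ell B_\tau(e)-\beta_t(e))]\big|^2\le C\epsilon_\tau+C\int dk\,\nu(dv)\,|\hat e|^2\big(1-q(tv|k|)\big)^2 .
\]
Here we expanded $(q(\tau\om)-q(t\ell\om))^2$ and used that $\nu$ has mass $m_0(\{0\})$. Letting $t\to0$ and $\tau\to\infty$, the first term of \eqref{two} tends to $i\E[F\beta(e)]$.

\emph{The second term.} By \eqref{incr} and \eqref{drift},
\[
\Lim\frac\ell\tau\E Y^2=(D+\epsilon_\tau)\|e\|^2,\qquad\Lim\frac\ell\tau\E\big[\E(Y|\eta(0))^2\big]\le\epsilon_\tau\|e\|^2 .
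\]
So the term tends to $\sigma\|e\|^2\E F$, provided that for fixed $\tau$
\begin{equation}\label{fact}
\Lim\Cov\big(F,\ell\Var(Y|\eta(0))\big)=0 .
\end{equation}
Write $\Var(Y|\eta(0))=\sum e_xe_yc_{xy}$, with $c_{xy}=\Cov(\delta h_x,\delta h_y|\eta(0))$. By Lemma \ref{fkg}, $c_{xy}\ge0$, and by \eqref{incr}, $\sum_y\E c_{0y}\le\theta\tau$. It is therefore enough to prove that $\Cov(F,c_{xy})\to0$ for fixed $y-x$, uniformly in $x$.

Now $c_{xy}$ is the conditional expectation, given $\eta(0)$, of $Z=\delta_\tau h_x(\delta_\tau h_y-\delta_{-\tau}h_y)$. Since $\E|\delta_sF|^2\le Cs/\ell$, we may replace $Z$ in $\Cov(F,Z)$ by the average of its first $T$ time translates, for any fixed $T$. By Lemma \ref{erg}, the variance of this average tends to zero as $T\to\infty$. This proves \eqref{fact}.
\end{proof}

On cylinder functions define a gradient with values in $L^2(\R)$ by $\partial W(e)=ieW(e)$, and put $\partial_g=\la g,\partial\,\cdot\ra$. Apply \eqref{gen} to both sides of $\E[W(e')\sH W(e)]=\E[W(e)\sH W(e')]$. This gives the first of the identities
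\begin{equation}\label{ibp}
\E[Z\beta(g)]=\sigma\E\,\partial_gZ,\qquad\E[Z\sH Z']=\sigma\E\la\partial Z,\partial Z'\ra ,
\end{equation}
for $Z=W(e+e')$ and $g=e-e'$, hence for all $g\in C_c^\infty$ by linearity. The second follows from the first and \eqref{gen}.

Let $\DD\subset L^2(\FF)$ be the closure of the cylinder functions in the form norm of $\sH$. The gradient and \eqref{ibp} extend to $\DD$. Multiplication by cylinder functions preserves $\DD$ and obeys the Leibniz rule. By trigonometric approximation, $\DD$ contains each bounded $C^1$ function, with bounded gradient, of finitely many interval averages of $h$, provided it is invariant under $h\mapsto h+1$.

\section{Observation of the height through noise}\label{s5}

\subsection{The short wavelengths carry no information}

Let $I$ be a finite union of unit intervals with integer endpoints. We regard the height at time $0$ as the function $x\mapsto h_{\lfloor\ell x\rfloor}$ in $L^2(I)$, normalized so that its average lies in $[0,1)$. For $\mu>0$ and an independent white noise $\gamma$ on $I$, let
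\[
y=h+\mu^{-1/2}\gamma .
\]
Let $\Pi_n$ be the projection on the functions constant on dyadic intervals of length $2^{-n}$, and $Q_n=\Pi_{n+1}-\Pi_n$. \emph{Conditioning on $y$ or on $\Pi_ny$ always means conditioning on its class modulo integer constants.}

Fix a representative of the class of $y$, and shift $h$ accordingly. The conditional law of $h$ is then proportional to
\begin{equation}\label{post}
\Psi(h)^2\exp\Big[\mu\int_Ihy-\frac\mu2\int_Ih^2\Big].
\end{equation}
It is log-supermodular, because the exponential is a product of one-site factors. Conditional covariances of heights refer to \eqref{post}; they do not depend on the representative.

\begin{lemma}\label{info}
Let $F$ be a uniformly square integrable family of functions of $\eta(0)$ and $\Pi_0\gamma$. For fixed $I$ and $\mu$,
\[
\lim_{n_0\to\infty}\Lim\E\big|\E[F|y]-\E[F|\Pi_{n_0}y]\big|^2=0 .
\]
\end{lemma}

\begin{proof}
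By approximation we may assume that $F$ takes values in a fixed finite set. By Pinsker's inequality it suffices to bound the mutual information
\[
\mathcal I(F;y\,|\,\Pi_{n_0}y)=\sum_{n_0\le n<\log_2\ell}\mathcal I(F;Q_ny\,|\,\Pi_ny).
\]
Each term is at most the mean relative entropy of the law of $Q_ny$, given $F$ and $\Pi_ny$, with respect to pure noise. Let $\mathcal G_n$ be generated by $F$ and $\Pi_{n+1}y$. The Gaussian logarithmic Sobolev inequality \cite{Gr} bounds relative entropy by half the relative Fisher information, which gives
\begin{equation}\label{lsi}
\mathcal I(F;Q_ny\,|\,\Pi_ny)\le\frac\mu2\E\big\|\E[Q_nh|\mathcal G_n]\big\|^2 .
\end{equation}
Put $T_n=2^{-n/2}$ and write $h=\bar h_n+A_n$, where $\bar h_n$ is the average of the height over the times $[0,T_n\ell]$.

\emph{a) The averaged part.} On a block of $d=2^{-n}\ell$ sites, $Q_nh$ is, up to sign, half the difference between the averages over the two halves. Its squared Fourier multiplier satisfies $\alpha_n(k)\le C\min\{(kd)^2,(kd)^{-2}\}$. Hence
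\[
\E\|Q_n\bar h_n\|^2\le C\int\frac{\alpha_n(k)}{k^2}\min\Big\{1,\frac2{T_n\ell\om}\Big\}S(dk,d\om).
\]
By \eqref{comp}, the region $|k|<k_0$ contributes at most $Cd/(T_n\ell)=C2^{-n/2}$. For $|k|\ge k_0$ we use $\sum_n\alpha_n\le C$ and $T_n\ell\ge\sqrt\ell$. The contribution of this region, summed over $n$, is at most $C\int\min\{1,2/(\sqrt\ell\om)\}dS$. This tends to zero by Lemma \ref{erg}.

\emph{b) The fluctuating part.} The same computation without time average, and \eqref{Sk}, give $\E\|\Pi_{n+1}h\|^2\le C(n+1)$. The mutual information $\mathcal I_n$ between the whole trajectory and $\mathcal G_n$ is at most $\frac\mu2\E\|\Pi_{n+1}h\|^2$ plus the entropy of $F$. So $\mathcal I_n\le C(n+1)$.

By \eqref{subg}, $\log\E e^{\la f,A_n\ra}\le T_n\|f\|^2$ for deterministic $f$ with $|f|\le\ell$. The variational formula for relative entropy then gives
\[
\E\la f,A_n\ra\le\mathcal I_n+T_n\E\|f\|^2
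\]
for every $\mathcal G_n$-measurable $f$ with $|f|\le\ell$. Let $b=\E[Q_nA_n|\mathcal G_n]$. The height increments are bounded by one, so $|b|\le2d$, and we may choose $f=b/(2T_n)$. We obtain $\E\|b\|^2\le4T_n\mathcal I_n\le C(n+1)2^{-n/2}$.

By a) and b), the $\Lim$ of the sum of \eqref{lsi} is at most $C\sum_{n\ge n_0}(n+1)2^{-n/2}$.
\end{proof}

\subsection{The height determines its own evolution}

\begin{lemma}\label{closed}
For every $g\in C_c^\infty$ and $n\ge0$, $\sH^n\beta(g)\in\DD$.
\end{lemma}

\begin{proof}
It suffices to prove that $e^{-t\sH}h(f)\in\DD$ for $t>0$ and $f\in C_c^\infty$ with $\int f=0$. Indeed, by \eqref{one} the derivatives in $t$ and the limit $t\to0$ exist in the form norm, and such $f$ are dense in every Sobolev space.

We may assume that $|f|\le1$ and that $f$ is supported in $[0,r]$, with $r$ an integer. Let $F_x=P_{t\ell}h_x$ and $F(f)=\sum f_xF_x$. By Lemma \ref{fkg}, each $F_x$ is an increasing function of the height. So \eqref{post} gives
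\begin{equation}\label{key}
\Cov(F_x,F_{x'}|y)\ge0\qquad\text{for all }x,x' .
\end{equation}

Choose $g\ge0$ in $C_c^\infty$, equal to $1$ on $[0,r]$, and an integer $R\ge\mu$. Put $g_R=g(\cdot/R)$ and $f^{(i)}=f(\cdot-ir)$, and let $I$ contain the support of $g_R$. Since $\sum_{0\le i<R}|f^{(i)}|\le g_R$, \eqref{key} implies
\[
\sum_{i=0}^{R-1}\E\Var(F(f^{(i)})|y)\le\E\Var(F(g_R)|y)\le\E\big(F(g_R)-y(g_R)\big)^2=t^2\E\beta_t(g_R)^2+\frac{\|g_R\|^2}\mu .
\]
The limit of $\E\beta_t(g_R)^2$ is at most $C\|g_R\|_{1/2}^2$, which does not depend on $R$. Hence, for some $i$ and with $C$ independent of $\mu$,
\[
\Lim\E\Var(F(f^{(i)})|y)\le C/\mu .
\]

By Lemma \ref{info}, the same holds with $\Pi_ny$ in place of $y$, for some $n$ and a larger $C$. Truncating the conditional expectation, we find uniformly bounded functions $\psi=\psi_{\ell,L}$, invariant under integer shifts, with $\Lim\E|F(f^{(i)})-\psi(\Pi_ny)|^2\le C/\mu$. Put $\Phi(X)=\E_\gamma\psi(X+\mu^{-1/2}\Pi_n\gamma)$. Then
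\[
\nabla\Phi(\Pi_nh)=\sqrt\mu\;\E_\gamma\big[\Pi_n\gamma\,\big(\psi(\Pi_ny)-F(f^{(i)})\big)\big].
\]
The inequalities of Jensen and Bessel give
\[
\Lim\E|F(f^{(i)})-\Phi(\Pi_nh)|^2\le C/\mu,\qquad\Lim\E\|\nabla\Phi(\Pi_nh)\|^2\le C .
\]

The derivatives of $\Phi$ are bounded uniformly in $\ell,L$. So $\Phi$ and $\nabla\Phi$ converge locally uniformly along the ultrafilters, and $\Phi(\Pi_nh)$ defines an element of $\DD$. Translate back by $ir$ and let $\mu\to\infty$. Then $e^{-t\sH}h(f)$ is the $L^2$ limit of a bounded sequence in the Hilbert space $\DD$, and so belongs to $\DD$.
\end{proof}

\section{A closed equation in the scaling limit}\label{s6}

\subsection{Locality of the acceleration}

Put $\Xi(f)=\sH\beta(f)\in\DD$. By \eqref{one} and \eqref{ibp},
\begin{equation}\label{acc}
\E\|\partial\,\Xi(f)\|^2\le C\|f''\|^2 .
\end{equation}
The partition of unity in the next proof is reminiscent of Baumann's analysis of canonical fields \cite{Ba}.

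\begin{lemma}\label{local}
There is a real $a\in L^2(\FF)$ such that $\partial\,\Xi(f)=-af''$ for all $f\in C_c^\infty$.
\end{lemma}

\begin{proof}
For $e\in\TT$, put $U_g=W(e)[\beta(g)-i\sigma\la e,g\ra]$. By Lemma \ref{closed}, $U_g\in\DD$. By \eqref{ibp}, $\E[U_gZ]=\sigma\E[W(e)\partial_gZ]$ for $Z\in\DD$. We study
\[
\Lambda_e(f,g)=\E[W(e)\,\partial_g\Xi(f)]=\sigma^{-1}\E[U_g\,\Xi(f)].
\]

\emph{a) $\Lambda_e$ is symmetric.} For a cylinder function $Z$, \eqref{ibp} gives $\sigma\E[Z\partial_e\beta(f)]=\E[Z\beta(e)\beta(f)]-\sigma^2\E\,\partial_f\partial_eZ$. Thus $\partial_e\beta(f)=\partial_f\beta(e)$, and
\[
\Lambda_e(f,g)=\E\la\partial U_g,\partial\beta(f)\ra=\E\big[W(e)\la\partial\beta(g),\partial\beta(f)\ra\big]+i\E[U_g\partial_f\beta(e)].
\]
The first term is symmetric. So is the second, because $\E[U_g\partial_fZ]$ is continuous in $Z\in\DD$ and equals $\sigma\E[W(e)\partial_g\partial_fZ]$ on cylinder functions.

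\emph{b) $\Lambda_e(f,g)=0$ if the support of $f$ is disjoint from those of $g$ and $e$.} Multiplying $g$ by a constant, we may assume $g\in\TT$. We may also assume $\int f=0$, since by \eqref{acc} we can subtract from $f$ a distant and very wide bump at a negligible cost. Put $e'=e-g$ and $W_t=e^{it\sH}We^{-it\sH}$.

On the lattice, the real time evolution of $h(f)$ differs from $h(f)$ by a time integral of evolved currents. A number conserving operator, supported in an interval where $g$ vanishes, commutes with $W(g)$, and likewise for $e'$. By the Lieb--Robinson bound, for small $s,t$ the operator $W_t(\epsilon f)$ therefore commutes with $W(e')W_s(g)$ on $\HH$. Taking expectations,
\[
\E\big[(e^{-is\sH}W(g)e^{is\sH}W(e'))\,e^{it\sH}W(\epsilon f)\big]=\E\big[(W(e')e^{is\sH}W(g))\,e^{-it\sH}W(\epsilon f)\big].
\]
Differentiate at zero once in $\epsilon$, once in $s$, and then twice in $t$. The result is
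\[
\E\big[\big(W(g)\sH W(e')-\sH W(e)-W(e')\sH W(g)\big)\,\Xi(f)\big]=0 .
\]
By \eqref{gen}, the expression in round brackets is $-2iU_g$.

\emph{c) The condition on $e$ can be dropped.} Let $f,g$ have disjoint supports. Split $f$ into $O(1/\epsilon)$ bounded smooth pieces $f_i$, with supports of length $\epsilon$. Choose $e_i\in\TT$ vanishing near the support of $f_i$, so that $e-e_i$ is bounded, has zero mean, and is supported in an interval of length $C\epsilon$. The $L^2$ norm of $W(e)-W(e_i)$ is at most $C\|e-e_i\|_{-1/2}\le C\epsilon$. By b), a) and \eqref{acc},
\[
|\Lambda_e(f_i,g)|=|\Lambda_e(g,f_i)-\Lambda_{e_i}(g,f_i)|\le C\epsilon\|f_i\|\|g''\|\le C\epsilon^{3/2}.
\]
Summing over $i$ and letting $\epsilon\to0$ gives $\Lambda_e(f,g)=0$. The $W(e)$ are total in $L^2(\FF)$. So $\partial_g\Xi(f)$ is symmetric in $f,g$, and vanishes when their supports are disjoint.

\emph{d) Conclusion.} Fix $Z\in L^2(\FF)$. By \eqref{acc}, $\E[Z\partial_g\Xi(f)]=\la g,Af''\ra$ for a bounded operator $A$ on $L^2(\R)$. If $f$ is affine on a bounded open interval $J$, it agrees there with test functions whose second derivative has arbitrarily small norm. By c), $Af''=0$ on $J$. These $f''$ are dense in $L^2(\R\setminus J)$, so $A$ does not enlarge supports. It is therefore multiplication by a bounded function.

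By symmetry, $\int A(f''g-fg'')=0$. Taking $g=1$ on the support of $f$ shows that this function is affine, hence constant. The constant is a bounded linear functional of $Z$, and we write it as $-\E[Za]$.
\end{proof}

\subsection{Solution of the equation}

\begin{lemma}\label{mix}
The variable $a$ is positive, $\sqrt a$ has law $\nu/D$, and $\beta(f)=\sqrt a\,h(|\partial_x|f)$. Given $a$, the $h(f)$ with $\int f=0$ are centered Gaussian variables of variance $\sigma\|f\|_{-1/2}^2/\sqrt a$. The additive constant of $h$ is uniform modulo $1$, and independent of them and of $a$.
\end{lemma}

\begin{proof}
By Lemma \ref{local}, $a$ is invariant under integer translations. So is $\chi(a)$, for bounded $\chi$. Approximate $\chi(a)$ in $L^2$ by a cylinder function, and average the latter over $n$ translations. The error does not increase, while the energy is $O(1/n)$. Hence $\chi(a)\in\DD$ and $\partial\chi(a)=0$. Thus $\chi(a)$ is constant along the process, and multiplication by it commutes with $e^{-t\sH}$.

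Let $Z=\chi(a)\Phi$, with $\Phi$ a cylinder function and $\chi$ of compact support. By \eqref{ibp} and Lemma \ref{local}, $\E[Z\sH\,\Xi(f)]=-\sigma\E[a\,\partial_{f''}Z]=-\E[Za\beta(f'')]$. By Lemma \ref{closed} all these variables are $\FF$-measurable, so
\begin{equation}\label{wave}
\sH^2\beta(f)=-a\,\beta(f'').
\end{equation}

Formula \eqref{one} identifies the closed span of the $e^{-t\sH}\beta(f)$ with $L^2(dk\,\nu(dv))$, where $\sH=v|k|$. This space contains every $h(f)$. By \eqref{wave}, multiplication by $a$ acts on it as multiplication by $v^2$, and so $\chi(a)$ acts as $\chi(v^2)$. For $\int f=0$, \eqref{ibp} and \eqref{one} now give
\[
\sigma\|f\|^2\,\E\chi(a)=\E[\chi(a)h(f)\beta(f)]=\tfrac12\|f\|^2\int\chi(v^2)\nu(dv).
\]
This identifies the law of $a$, and $a>0$ because $\nu(\{0\})=0$. The formula for $\beta(f)$ follows from $\sH=v|k|$.

Finally, \eqref{ibp} gives $\E[W(e)\beta(g)|a]=i\sigma\la e,g\ra\E[W(e)|a]$. If $\int f=0$, take $e=sf$ and let $g\to|\partial_x|^{-1}f$ in $\|\cdot\|_{1/2}$. We get
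\[
\frac d{ds}\E[W(sf)|a]=-s\,\frac{\sigma\|f\|_{-1/2}^2}{\sqrt a}\,\E[W(sf)|a],
\]
which is the equation of the claimed Gaussian law. If $\int e\ne0$, take $g=1$ on the support of $e$, with $\|g\|_{1/2}$ arbitrarily small; a logarithmic cutoff does this. We get $\E[W(e)|a]=0$, which is the statement on the additive constant.
\end{proof}

\subsection{There is only one velocity}

\begin{lemma}\label{det}
The variable $a$ is constant.
\end{lemma}

\begin{proof}
We observe the height on $I=I_1\cup I_2$, with $I_1=[0,1]$ and $I_2=[X,X+1]$. Let $h^{(i)}$ and $\gamma_i$ be the integrals of $h$ and $\gamma$ over $I_i$. Fix a smooth $e\neq0$ supported in $I_1$, with zero mean and $|e|\le1$. Let $A_1=\cos h(e)$, and let $A_2$ be its translate by $X$. The functions $h^{(i)}\pm A_i$ are increasing, so \eqref{post} gives
\begin{equation}\label{dom}
\E\Cov(A_1,A_2|y)\le\E\Cov(h^{(1)},h^{(2)}|y)=\mu^{-1}\E\Cov(\gamma_1,\gamma_2|y).
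\end{equation}

This inequality passes to the limit field of Lemma \ref{mix}. Indeed, Lemma \ref{info} lets us replace $y$ by $\Pi_ny$, with an error that vanishes as $n\to\infty$. For fixed $n$ the conditional expectations are ratios of periodized Gaussian convolutions, which converge with the law of the field. Then we let $n\to\infty$ and use martingale convergence.

In the limit, $y$ consists of three parts: $\Delta=y(1_{I_2})-y(1_{I_1})$, the field $y^\circ=(1-\Pi_0)y$, and the average of $y$ modulo $1$. The last is independent of $a$, $\gamma$ and the height differences, so we can discard it. Given $a$, the other two are Gaussian. The variance of $\Delta$ is asymptotic to $2\sigma(\pi\sqrt a)^{-1}\log X$. Its covariance with $y^\circ$ is bounded in $L^2(I)$ uniformly in $X$, because the covariance kernel of $h$ is logarithmic. Hence $\Var(\Delta|y^\circ,a)\to\infty$ as $X\to\infty$. Since $\gamma_1+\gamma_2$ is independent of $y$,
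\[
\E\Cov(\gamma_1,\gamma_2|y)=\tfrac14\E\big[\E(\gamma_2-\gamma_1|y)^2\big]\le\E\frac1{\mu\Var(\Delta|y^\circ,a)}\longrightarrow0 ,
\]
the last integrand being bounded by $1/2$.

Now let $X\to\infty$ and then $\mu\to0$. Given $a$, the Gaussian family
\[
h(e),\quad h(e(\cdot-X)),\quad\Delta/\sqrt{\log X},\quad\sqrt\mu\,y^\circ
\]
converges in total variation to a family of four independent components, because its covariance converges in Hilbert--Schmidt norm to an invertible block diagonal one. The third component becomes a Gaussian variable $\Gamma$ of variance $2\sigma/(\pi\sqrt a)$, and the fourth becomes white noise.

The left side of \eqref{dom} therefore tends to $\E\Var(\alpha(a)|\Gamma)$, where $\alpha(a)=\E[A_1|a]$ is strictly increasing. By \eqref{dom} this limit vanishes, so $a$ is a function of $\Gamma$. But the conditional laws of $\Gamma$ given $a$ are mutually equivalent. Hence $a$ is constant.
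\end{proof}

\section{Proof of Theorem \ref{main}}

The case $D=0$ was settled after \eqref{Sk}. If $D>0$, Lemmas \ref{mix} and \ref{det} give $\nu=D\delta_v$ with $v>0$. By Lemma \ref{vel}, $v$ does not depend on the ultrafilters.

\subsection{The free boson: proof of \eqref{boson}}

On functions of zero mean, $h$ is a Gaussian field with variance $(\sigma/v)\|f\|_{-1/2}^2$, and $\sigma/v=K/2\pi$. Equation \eqref{gen} becomes
\[
\sH W(e)=W(e)\big[iv\,h(|\partial_x|e)+\sigma\|e\|^2\big].
\]
Since $\sH$ is closed, this extends to Schwartz functions $e$ whose transform vanishes near $0$. The right side is the action of the second quantization of $v|k|$ on the Fock space of $h$. The span of these $W(e)$ is dense in the Fock space and invariant under the corresponding Ornstein--Uhlenbeck semigroup, so it is a core. Thus the Fock space reduces $\sH$, which acts there as the free boson Hamiltonian.

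The operators $e^{i\rho_\ell(\varphi)}$ and $e^{-\ell zH}$ induce $W(-\varphi')$ and $e^{-z\sH}$. So Wick's rule gives \eqref{boson} along the ultrafilters. As these are arbitrary, the limit exists.

\subsection{The response functions: proof of \eqref{resp}}

Suppose that $(p,p_0)\to0$ with $|p_0/p|\to u\in[0,\infty]$. If $0<u<\infty$, \eqref{Dm} and Lemma \ref{vel} give $\hat D\to Du^2/(u^2+v^2)$. Since $\hat D$ increases with $|p_0|$, this also gives $\hat D\to0$ for $u=0$, and $\liminf\hat D\ge D$ for $u=\infty$. In the last case $\limsup\hat D\le D$, by the weak continuity of $m_p$. This proves the first formula in \eqref{resp}, and the second follows from \eqref{Dm}.

By \eqref{Sk}, $S(k)/|k|\to K/2\pi$. Integrating $S$ against $\sin^2(k\ell/2)/(2\pi\sin^2(k/2))$ gives item 3. This completes the proof of Theorem \ref{main}. \qed

\medskip\noindent{\bf Remark.} Let $\varphi_R=2\pi$ on $[0,R]$, with ramps of fixed shape at the two ends. Up to a phase, $e^{i\rho_\ell(\varphi_R)}$ is the product of two twist operators, of momenta $\pm2\pi\rho$, localized near $0$ and $\ell R$. By \eqref{boson}, the limit of its expectation decays as $R^{-2K}$. So for these smeared operators the exponent is fixed by the same $K$ as the amplitudes in \eqref{resp}. The corresponding question for microscopic operators of spinning fermions is raised in Remark 1 of the second paper in \cite{BFM}.

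\appendix
\section{Proof of Theorem \ref{half}}

The potential satisfies \eqref{conv}, and $e^{-r/r_0}/r=\int_0^{e^{-1/r_0}}s^{r-1}ds$ has the required form. We obtain \eqref{comp} by the standard method of Gaussian domination \cite{DLS,FILS,KLS}.

Let $\hat w(k)=\sum_{r\ne0}w(|r|)e^{ikr}$, and let $A$ be the convolution operator on $\Z_L$ with symbol $\hat A(k)=\lambda[\hat w(k)-\hat w(\pi)]$. Note that $\hat A(0)>0$. Put $\zeta_x=n_x-\frac12$. In terms of hard core bosons $b_x$, on the space of all particle numbers and for real $g$, define
\[
H(g)=-\frac12\sum_x(b_x^*b_{x+1}+b_{x+1}^*b_x)+\frac12\la\zeta+g,A(\zeta+g)\ra .
\]
For $N=L/2$, $H(0)$ equals $H_L$ up to a constant.

Exchange particles and holes on the odd sites, and put $\tilde g_x=(-1)^xg_x$. The Hamiltonian becomes
\[
-\frac12\sum_x(b_xb_{x+1}+b^*_xb^*_{x+1})+\frac14\sum_{x\ne y}J(x-y)(\zeta_x+\tilde g_x-\zeta_y-\tilde g_y)^2 ,
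\]
where $J(r)=(-1)^{r-1}\lambda w_L(r)$. Cut the ring at two opposite bonds, and number the sites of each half by $1,\dots,L/2$, starting from the same cut. The coupling between the halves is
\[
J(x+y-1)=\lambda\int\frac{(-s)^{x-1}(-s)^{y-1}+(-s)^{L/2-x}(-s)^{L/2-y}}{1-s^L}\,\varpi(ds),
\]
which is a positive semidefinite matrix. So, if $\tilde g^\pm$ are the restrictions of $\tilde g$ to the halves, the Hamiltonian has the form
\[
B(\tilde g^-)\otimes1+1\otimes B(\tilde g^+)-\sum_iC_i(\tilde g^-)\otimes C_i(\tilde g^+),
\]
with real matrices $B$ and $C_i$.

For such Hamiltonians the partition function satisfies $Z(\tilde g^-,\tilde g^+)^2\le Z(\tilde g^-,\tilde g^-)Z(\tilde g^+,\tilde g^+)$ \cite{DLS}. The chessboard estimate \cite{FILS} then bounds $Z(\tilde g)$ by the geometric mean of its values on the constant fields $\tilde g_x$. A constant field does not change the Hamiltonian. Letting the temperature tend to zero, we get
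\begin{equation}\label{gd}
\inf{\rm spec}\,H(g)\ge\inf{\rm spec}\,H(0).
\end{equation}

Regard a ground state at $g=0$ as a matrix $\psi$ indexed by the configurations of the two halves. The mean of the energies of $(\psi\psi^*)^{1/2}$ and $(\psi^*\psi)^{1/2}$ is at most that of $\psi$ \cite{KLS}. So there is a positive semidefinite ground state, and it has a nonzero diagonal entry. In the original variables, diagonal entries correspond to $N=L/2$. Hence $\Psi$ is a ground state of $H(0)$.

Second order perturbation theory in \eqref{gd}, within the sector $N=L/2$, gives
\[
2\la\zeta(Ag)H^{-1}\zeta(Ag)\ra\le\la g,Ag\ra,\qquad\zeta(f)=\sum_xf_x\zeta_x .
\]
This is \eqref{comp} at finite $L$, with bound $1/\hat A(k)$. It passes to the limit $L\to\infty$ because $1/\om$ is lower semicontinuous. \qed

\end{document}
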